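\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathfrak L}
\newcommand{\h}{\mathfrak h}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\claim}[1]{\medskip\noindent\textit{#1}\smallskip}

\begin{document}

\title[Rigidity from a multiple Lyapunov exponent]{Rigidity of negatively curved manifolds with a multiple Lyapunov exponent}
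\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the geodesic flow of a closed negatively curved manifold $M$ of dimension at least three. We prove that $M$ is locally symmetric if and only if two of the positive Lyapunov exponents of the Liouville measure coincide. No pinching and no comparison manifold are assumed. The proof rests on a holonomy theorem: unless $M$ is locally symmetric, the derivative of the flow preserves no approximately smooth structure beyond the symplectic one. We also obtain hyperbolic rank rigidity in negative curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature and dimension $m+1\geq3$. Denote by $g_t$ its geodesic flow on the unit tangent bundle $SM$ and by $\alpha$ the contact form. The bundle
$$V=\ker\alpha=E^s\oplus E^u$$
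carries the invariant symplectic form $\omega=d\alpha$. The Lyapunov exponents of the Liouville measure on $E^u$ are $0<\lambda_1\leq\dots\leq\lambda_m$.

If $M$ is locally symmetric, the smallest exponent is multiple. Our question is how much geometry can be recovered from coincidences among these $m$ numbers. Butler \cite{Bu1} proved that $\lambda_1=\dots=\lambda_m$ forces constant curvature when $M$ is quarter-pinched. He also characterized the locally symmetric spaces, within their homotopy type, by the exponents of all periodic orbits \cite{Bu2}. In the opposite direction, Mitsutani \cite{Mi} proved that the spectrum is simple for an open and dense set of quarter-pinched metrics. We determine exactly when it is simple.

\begin{maintheorem}
The manifold $M$ is locally symmetric if and only if $\lambda_i=\lambda_{i+1}$ for some $i$.
\end{maintheorem}

In particular, $M$ is locally symmetric as soon as its Liouville spectrum is proportional to that of a real, complex, quaternionic or Cayley hyperbolic space.

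The starting point is the argument of Micena and Tahzibi \cite{MT} on the three-torus; see also Saghin and Yang \cite{SY}. There, entropy is carried by a conjugacy, an equality of exponents turns this into Pesin's formula, and Ledrappier's theorem makes the conjugacy smooth along an expanding foliation. We replace the conjugacy by a measurable invariant section of a Grassmann bundle, which a multiple exponent provides. The leafwise smoothness so obtained leads to invariant structures with the following weak regularity.

\begin{definition}
A measurable function, section or subbundle is \emph{approximately smooth} if, in local charts, for all $N$ and $\varepsilon>0$ it agrees with a $C^N$ map outside a set of measure $\varepsilon$.
\end{definition}

Our second result says that such structures exist only in the symmetric case.

\begin{maintheorem}
Suppose that $M$ is not locally symmetric. If $K$ is an approximately smooth flow-invariant subbundle of a tensor power of $V$, then $K_x$ is invariant under the whole group $\Sp(V_x,\omega)$ for a.e.\ $x$.
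\end{maintheorem}

Recall that $M$ has \emph{higher hyperbolic rank} if every geodesic carries a nonzero normal Jacobi field which, wherever it does not vanish, makes curvature $-1$ with the geodesic.

\begin{corollary}\label{rank}
If $M$ has higher hyperbolic rank, then it is locally symmetric.
\end{corollary}

For curvature at most $-1$ this is a theorem of Hamenst\"adt \cite{Ha}. For curvature in $[-1,0)$ it was conjectured by Connell, Nguyen and Spatzier (see \cite[Conjecture 2]{Hu}). It was known under quarter-pinching \cite{CNS1} and near locally symmetric metrics \cite{CNS2,Hu}. We do not need $-1$ to be an extreme value of the curvature.

Katok's entropy conjecture, known near real and complex hyperbolic metrics by Humbert \cite{Hu}, has recently been settled in a preprint of OpenAI \cite{OAI}. It also follows from our results (Corollary \ref{katok}), and we do not claim it as new. We know \cite{OAI} only through its abstract and use nothing from it; the methods may overlap.

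Several of our tools adapt older ones. Lemma \ref{entropy} is a form of the invariance principle \cite{Le,AV}, whose link with entropy is developed in \cite{TY}. Smooth envelopes of invariant bundles go back to Foulon and Labourie \cite{FL}. Lemma \ref{relations} uses the method of non-stationary normal forms \cite{KS}, and Proposition \ref{envelope} that of Journ\'e \cite{Jo}. The Lie algebra of Section 5 is a variant of constructions of Zimmer \cite{Zi}, Gromov \cite{Gr} and Malgrange \cite{Ma}, and its use follows the plan of Benoist, Foulon and Labourie \cite{BFL}.

\section{Preliminaries}

We use the following results.

\begin{theorem}[\cite{LY}]\label{LY}
If an invariant measure of a $C^2$ diffeomorphism of a compact manifold satisfies Pesin's entropy formula, then its conditional measures on unstable manifolds are equivalent to the leaf volume.
\end{theorem}

\begin{theorem}[\cite{BFL,BCG,Yu}]\label{BFL}
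If $E^s$ and $E^u$ are $C^\infty$, then $M$ is locally symmetric. If the flow preserves a continuous conformal structure on $E^u$, then $M$ has constant curvature.
\end{theorem}

\begin{theorem}[\cite{LT}]\label{LT}
Let $u$ be measurable on a measurable set $\Lambda\subset\R^d$. Suppose that for a.e.\ $x\in\Lambda$ and every $N$ there is a polynomial $P$ with $u(y)-P(y)=O(|y-x|^N)$ as $y\to x$ in $\Lambda$. Then $u$ is approximately smooth on $\Lambda$.
\end{theorem}

\begin{theorem}[\cite{Jo}]\label{Jo}
A continuous function which is uniformly $C^\infty$ along two transverse foliations with uniformly $C^\infty$ leaves is $C^\infty$.
\end{theorem}

Two $C^N$ functions that agree on a set have the same $N$-jet at almost every point of it. So approximately smooth functions have well defined, approximately smooth derivatives, which obey the usual rules. The class is stable under smooth operations and under patching along countable measurable partitions. Hence kernels, images and spans of countable families are again approximately smooth.

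Put $f=g_1$; it is ergodic. Fix a smooth metric on $SM$ and $\lambda>0$ with $\|Df|E^s\|,\|Df^{-1}|E^u\|\leq e^{-\lambda}$, scaled so that unit balls are small. The strong foliations are $W^s,W^u$. They are H\"older and absolutely continuous, and the weak leaves are dense. The flip $\iota(v)=-v$ preserves the measure, reverses the flow, and sends $\omega$ to $-\omega$.

Let $W_x$ be the unit ball of $W^s(x)$, let $B^s_n(x)=f^n(W_{f^{-n}x})$, and define $B^u_n(x)$ likewise. By bounded distortion, Vitali's covering argument applies to these sets. So for a.e.\ point $x$ of a measurable set $\Lambda$, the proportion of $\Lambda$ in $B^s_n(x)$ and in $B^u_n(x)$ tends to $1$.

A \emph{smooth cocycle} is a smooth vector bundle $\E$ over $SM$ with a smooth linear lift of the flow. \emph{Invariant} means measurable and flow-invariant modulo null sets. An invariant subbundle is the sum of its intersections with the Oseledets spaces. In a flow box we trivialize $\E$ along the orbits. Invariant objects then live on the local orbit space, where the weak leaves become two transverse families of \emph{plaques}.

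An invariant object is \emph{$s$-smooth} if it has a version that is $C^\infty$ along a.e.\ stable leaf; \emph{$u$-smooth} is defined likewise. We often use the following consequence of Poincar\'e recurrence: an invariant property that holds near a.e.\ $x$ in $W^s(x)$ holds on the whole of a.e.\ stable leaf.

\begin{lemma}\label{good}
Let countably many closed fiberwise relations hold a.e.\ between $s$-smooth and $u$-smooth invariant objects. One can discard a null set of weak leaves so that the relations hold at every intersection of a remaining weak stable leaf with a remaining weak unstable leaf.
\end{lemma}

\begin{proof}
In a product box, Lusin's theorem covers almost all plaques by countably many compact families on which the objects depend continuously on the plaque. Replace each family by the support of its measure. On the product of a stable and an unstable family the relations hold a.e., hence everywhere. Do this in finitely many boxes covering $SM$, and discard the leaves which contain an uncovered plaque.
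\end{proof}

We call the remaining leaves \emph{good}. For every $\delta>0$, a large compact disc in one good weak unstable leaf meets each stable leaf in a $\delta$-dense set. Hence:
\begin{equation}\label{net}
\parbox{0.85\textwidth}{an object that is both $s$-smooth and $u$-smooth is bounded, by a constant depending only on $\delta$, on a $\delta$-dense subset of each good stable leaf.}
\end{equation}

Let $T$ denote pull-back by $f$. It takes sections over $W_{fx}$ to sections over $W_x$. We write $\|\cdot\|_N$ for the $C^N$ norms on these balls.

\begin{lemma}\label{contraction}
For every $\kappa>0$ and all large $N$ there are $C,\delta>0$ such that, for every $\delta$-dense $Z\subset W_x$,
$$\|T\tau\|_N\leq e^{-\kappa}\|\tau\|_N+C\sup_Z|T\tau|.$$
\end{lemma}

\begin{proof}
Let $A$ bound the cocycle and its inverse at time one. The derivatives of order $N$ of $T\tau$ are at most $Ae^{-N\lambda}\|\tau\|_N$ plus a multiple of the $C^{N-1}$ norm of $\tau$ on $f(W_x)$. That norm is at most a multiple of $\|T\tau\|_{N-1}$. Now use $\|\cdot\|_{N-1}\leq\varepsilon\|\cdot\|_N+C_\varepsilon\|\cdot\|_0$ and $\|\cdot\|_0\leq\sup_Z|\cdot|+\delta\|\cdot\|_1$.
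\end{proof}

Only uniform smoothness along stable leaves was used. So the lemma also holds for the normal bundle of $W^s$.

Let $F\subset\E$ be an invariant subbundle. A \emph{relation} on a stable leaf is a smooth section of $\E^*$ over the leaf that annihilates $F$ a.e. The next lemma says that an approximate relation is close to a true one.

\begin{lemma}\label{relations}
Let $\Lambda$ be measurable. For every $j$ there is $C_j$ such that the following holds for a.e.\ $x\in\Lambda$. For every $\kappa$ there is $N$ such that, for all large $n$ and all $C^N$ sections $\tau$ of $\E^*$ over $W_x$, the $j$-jet of $\tau$ at $x$ is within
$$e^{C_jn}\Big(\operatorname*{ess\,sup}_{\Lambda\cap B^s_n(x)}\|\tau|F\|+e^{-\kappa n}\|\tau\|_N\Big)$$
of the $j$-jet of a relation.
\end{lemma}

\begin{proof}
Say that a jet $P$ along $W^s$ has weight $w$ if $\|T^nP\|=e^{-wn+o(n)}$ as $n\to\pm\infty$. Let $w_j$ bound the absolute values of the weights of $j$-jets. We may assume $\kappa>w_j$. Take $N>j$ with $\theta=N\lambda-\log A>\kappa$. If the $(N-1)$-jet of $\tau$ vanishes at the center, then
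\begin{equation}\label{flat}
\|T^n\tau\|_0\leq Ce^{-\theta n}\|\tau\|_N.
\end{equation}
By Lemma \ref{contraction}, $\|T^n\tau\|_{N'}\leq C_{N'}e^{-\theta n}\|\tau\|_{N'}$ for all large $N'$.

Let $\rho$ extend $(N-1)$-jets linearly to sections, with uniform bounds. Let $J_x$ be the sum of the spaces of $(N-1)$-jets of weight at most $\kappa$. For $P\in J_x$, the estimates above show that
$$\hat P=\lim_{n\to\infty}T^n\rho(T^{-n}P)$$
exists in $C^\infty$. It has jet $P$, the construction commutes with $T$, and so $\hat P$ extends to the whole leaf.

Let $P$ be the component in $J_x$ of the jet of $\tau$, and let $Q$ be the rest. Write $T^n(\tau-\hat P)$ as
$$T^n(\tau-\hat P-\rho Q)+\sum_{i=1}^nT^{n-i}(T\rho T^{i-1}Q-\rho T^iQ)+\rho T^nQ.$$
Then \eqref{flat} gives
\begin{equation}\label{rest}
\|T^n(\tau-\hat P)\|_0\leq C(x)e^{-\kappa n}\|\tau\|_N.
\end{equation}

Let $\mathcal N_x$ be the space of $P'\in J_x$ such that $\hat P'$ annihilates $F$ a.e.\ on $W_x$. We have $T\mathcal N_{fx}\subset\mathcal N_x$, with equality a.e.\ by ergodicity. So these $\hat P'$ are relations on the whole leaf. The $L^2$ norm of $\hat P'|F$ is a norm on the finite-dimensional space $J_x/\mathcal N_x$, equivalent to the essential supremum. Hence there are a constant $C$ and a set of positive measure of points $z$ such that
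$$\operatorname{dist}(P',\mathcal N_z)\leq C\operatorname*{ess\,sup}_S\|\hat P'|F\|$$
whenever $W_z\setminus S$ has measure less than $1/C$.

For large $n$ there is $n'\in[n,2n]$ such that $z=f^{-n'}x$ is in this set. By density we may take $S=f^{-n'}(\Lambda\cap B^s_{n'}(x))$. If $\eta$ is the essential supremum in the statement, \eqref{rest} gives
$$\operatorname{dist}(T^{n'}P,\mathcal N_z)\leq C(x)\big(A^{n'}\eta+e^{-\kappa n'}\|\tau\|_N\big).$$
The space $\mathcal N$ is graded by the weights. So each component of $P$ of weight at most $w_j$ is within $e^{(w_j+1)n'}$ times this quantity of $\mathcal N_x$. The other components, and $Q$, have zero $j$-jet.
\end{proof}

The \emph{stable envelope} $\bar F$ of $F$ is the common kernel of all relations.

\begin{proposition}\label{leafwise}
The envelope $\bar F$ is an invariant $s$-smooth subbundle, and it is the smallest $s$-smooth subbundle containing $F$. If $F$ is approximately smooth, then $F$ and all its jets on $SM$ are $s$-smooth and $u$-smooth.
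\end{proposition}

\begin{proof}
By the previous proof with $j=0$ and $\kappa>C_0$, the values of the relations at a.e.\ $x$ are the values of $\mathcal N_x$. So they form an invariant subbundle, of some rank $r$. Along a leaf the rank is lower semicontinuous and equals $r$ a.e. It therefore equals $r$ near a.e.\ point, and on the whole leaf by recurrence. This gives the smoothness of $\bar F$; minimality is clear.

Let $F$ be approximately smooth, take $\kappa>C_0$, and let $\Lambda$ be a set on which $F$ agrees with a $C^N$ subbundle. For a.e.\ $x\in\Lambda$, a covector annihilating $F_x$ extends to a $C^N$ section annihilating $F$ over $\Lambda$ near $x$. Letting $n\to\infty$ in Lemma \ref{relations}, we see that the covector is the value of a relation. So $F=\bar F$. The same applies to the bundle of $j$-jets of sections of $F$, which is an approximately smooth invariant subbundle of a smooth cocycle. Reversing time gives the $u$-smoothness.
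\end{proof}

On a good leaf, the leafwise derivatives of these jets are given by the higher jets, since this holds a.e. By Borel's lemma they are the jets of a smooth subbundle defined near the leaf. A differential identity that holds a.e.\ holds for this extension up to errors flat along the leaf. We then say that it holds \emph{formally}.

\begin{proposition}\label{hartogs}
An approximately smooth invariant section $\tau$ of a smooth cocycle agrees a.e.\ with a $C^\infty$ section.
\end{proposition}

\begin{proof}
Proposition \ref{leafwise}, applied to the line spanned by $(\tau,1)$, and recurrence show that $\tau$ is $s$-smooth and $u$-smooth. By \eqref{net} and Lemma \ref{contraction}, on good leaves
$$\|\tau|W_x\|_N\leq\tfrac12\|\tau|W_{fx}\|_N+C_N.$$
By recurrence $\|\tau|W_x\|_N\leq2C_N$ for a.e.\ $x$. The same holds along unstable leaves, and by invariance along weak unstable leaves. By Lemma \ref{good} and the local product structure, $\tau$ extends to a continuous section. The bounds pass to all leaves, and Theorem \ref{Jo} applies.
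\end{proof}

This argument does not apply to subbundles, which could have singularities. Section 4 gets around that difficulty.

\section{Proof of Theorem A}

In this section we deduce Theorem A and the corollaries from Theorem B. We begin with the entropy argument. Write $\E_\mu$ for the Oseledets space of exponent $\mu$, and $\E_{>\mu}$, $\E_{<\mu}$ for the obvious sums.

\begin{lemma}\label{entropy}
If $K_0\subset\E_\mu$ is an invariant subbundle, then $K^+=K_0\oplus\E_{>\mu}$ is $u$-smooth and $K^-=K_0\oplus\E_{<\mu}$ is $s$-smooth.
\end{lemma}

\begin{proof}
Push the Liouville measure by the section $K^+$ to the Grassmann bundle of $\E$. This is a measurable conjugacy, so the new measure has entropy $\sum\lambda_i$. Its exponents are those of $f$ together with those of $\operatorname{Hom}(K^+,\E/K^+)$, and the latter are non-positive. So it satisfies Pesin's formula. By Theorem \ref{LY}, almost every point of almost every local unstable manifold lies on the graph of $K^+$. These manifolds are smooth and project diffeomorphically onto open pieces of unstable leaves. Recurrence completes the proof for $K^+$. For $K^-$, reverse time.
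\end{proof}

The next proposition converts a relation between a $u$-smooth and an $s$-smooth object into an approximately smooth structure.

\begin{proposition}\label{envelope}
The stable envelope of a $u$-smooth invariant line bundle $F\subset\E$ is approximately smooth.
\end{proposition}

\begin{proof}
We work in a small product box of the orbit space, with a trivialization $\E=\R^{d'}\oplus\R^{d''}$. Let $\Lambda^s$ be a union of good stable plaques over which $\bar F$ is the graph of a matrix function $\Theta$, with each $C^N$ norm of $\Theta$ uniformly bounded. Let $\Lambda^u$ be a union of good unstable plaques on which $F$ is spanned by a unit section $(F',F'')$, with each $C^N$ norm uniformly bounded. Countably many such sets $\Lambda^s\cap\Lambda^u$ cover almost everything. By Lemma \ref{good},
\begin{equation}\label{graph}
F''=\Theta F'\quad\text{on }\Lambda^s\cap\Lambda^u.
\end{equation}
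Fix a typical point $x$ of this set. By Theorem \ref{LT}, it suffices to show that $\Theta|\Lambda^s$ has Taylor expansions of all orders at $x$. We write $a_n\lesssim b_n$ if $|a_n|\leq C_\varepsilon e^{\varepsilon n}b_n$ for every $\varepsilon>0$.

\claim{Claim 1: There are smooth functions $z_1,\dots,z_m$ on the orbit space, giving coordinates on $W^u_{loc}(x)$, with the following property. For each $\varepsilon>0$, uniformly for $q\in B^u_n(x)$ and $t\in W^s(q)$ with $d(t,q)\leq e^{-\varepsilon n}$,
$$z_i(q)\lesssim e^{-\lambda_in},\qquad z_i(t)-z_i(q)\lesssim e^{-(\lambda_i+\lambda)n}.$$}

Take covectors annihilating $E^s_x$ and dual to an Oseledets basis of $E^u_x$. The $N$-jets of functions on the orbit space form a smooth cocycle. Lift each covector, compatibly in $N$, to jets lying in the Oseledets space of the same exponent. Let $z_i$ have these jets.

Let $\varphi_j$ be a polynomial representative at $f^jx$ of the $N$-jet of $z_i\circ f^{-j}$. Then $\|\varphi_j\|\lesssim e^{-\lambda_ij}$, and $\varphi_j-\varphi_{j+1}\circ f$ has zero $N$-jet at $f^jx$. Write
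$$z_i=(z_i-\varphi_0)+\sum_{j<n}(\varphi_j-\varphi_{j+1}\circ f)\circ f^j+\varphi_n\circ f^n.$$
We have $d(f^jq,f^jx)\leq e^{-\lambda(n-j)}$ and $d(f^jt,f^jq)\leq e^{-\lambda j-\varepsilon n}$. Therefore
\begin{align*}
z_i(q)&\lesssim\sum_{j\leq n}e^{-\lambda_ij}e^{-N\lambda(n-j)},\\
z_i(t)-z_i(q)&\lesssim\sum_{j\leq n}e^{-(\lambda_i+\lambda)j}\big(e^{-\lambda(n-j)}+e^{-\varepsilon n}\big)^N.
\end{align*}
Taking $N$ large proves the claim.

\medskip
Complete $z$ to coordinates $(y,z)$ with $y=0$ on $W^u_{loc}(x)$. We parametrize stable plaques by $y$ and unstable plaques by $z$. Put $Z_n=\Lambda^s\cap B^u_n(x)$ and $\hat z_i=e^{\lambda_in}z_i$. In the coordinates $\hat z$, the set $Z_n$ lies in a ball of radius $e^{o(n)}$ and has measure at least $e^{-o(n)}$. So for polynomials $Q$ in $\hat z$ of a fixed degree, the Remez inequality gives
\begin{equation}\label{remez}
\|Q\|\lesssim\sup_{Z_n}|Q|.
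\end{equation}
This remains true if each point of $Z_n$ is moved by $\lesssim e^{-\lambda n}$ in the coordinates $\hat z$.

Consider a family of functions $e_q(y)$, $q\in Z_n$, with each $C^N$ norm $\lesssim1$. Say that it has \emph{order $\mu$} if each Taylor coefficient at $y=0$ is $\lesssim e^{-\mu n}$. By Taylor's formula, this holds if and only if $e_q\lesssim e^{-\mu n}$ on $|y|\leq e^{-\varepsilon n}$ for every $\varepsilon>0$. For instance, by Claim 1 the function $z_i-z_i(q)$ on the plaque of $q$ has order $\lambda_i+\lambda$.

\claim{Claim 2: For every $\mu\geq0$ there is a smooth matrix function $P$ such that the restrictions $e_q$ of $\Theta-P$ to the stable plaques of the points $q\in Z_n$ have order $\mu$.}

This is trivial for $\mu=0$. We pass from $\mu$ to $\mu+\lambda$. Fix an integer $D>1+\mu/\lambda$ and a small $\varepsilon>0$. Let $p\in\Lambda^u\cap W^s_{loc}(x)$ satisfy $|y(p)|\leq e^{-\varepsilon n}$. On the unstable plaque of $p$, let $Q_p(z)$ be the Taylor polynomial of degree $D$ of $F''-PF'$ at $z=0$.

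For $q\in Z_n$, let $t$ be the intersection of this plaque with the stable plaque of $q$. By Claim 1, $d(t,p)\lesssim e^{-\lambda n}$ and $\hat z(t)-\hat z(q)\lesssim e^{-\lambda n}$. By \eqref{graph}, the value of $F''-PF'$ at $t$ is $e_q(y(t))F'(t)\lesssim e^{-\mu n}$. So by \eqref{remez} the coefficients of $Q_p$ in $\hat z$ are $\lesssim e^{-\mu n}$. We may then replace $t$ by $p$ on one side and by $q$ on the other:
\begin{equation}\label{separate}
e_q(y(p))F'(p)-Q_p(z(q))\lesssim e^{-(\mu+\lambda)n}.
\end{equation}

Choose interpolation nodes $q_i\in Z_n$ for degree $D$ that maximize the Vandermonde determinant up to a factor $2$. Their Lagrange polynomials $\ell_i$ are bounded by $2$ on $Z_n$. Put
$$\tau_q(y)=e_q(y)-\sum_i\ell_i(z(q))\,e_{q_i}(y).$$
In this combination the polynomial in \eqref{separate} cancels, so
$$\tau_q(y(p))F'(p)\lesssim e^{-(\mu+\lambda)n}.$$
Apply Lemma \ref{relations} to the rows of $(\tau_q,0)$, with $\Lambda=\Lambda^u$, at time $\lceil2\varepsilon n/\lambda\rceil$, and with $\kappa$ large in terms of $\varepsilon$. Every relation has the form $(-\beta\Theta,\beta)$, so the distance to the jets of relations controls the jet of $\tau_q$. The loss is $e^{2C_j\varepsilon n/\lambda}$, and $\varepsilon$ is arbitrary. Hence $\tau_q$ has order $\mu+\lambda$.

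Thus each Taylor coefficient $\partial^Ie_q(0)$ is approximated on $Z_n$, with error $\lesssim e^{-(\mu+\lambda)n}$, by a polynomial $p_{I,n}(z(q))$ of degree at most $D$. Put $w(J)=\sum J_i\lambda_i$. By \eqref{remez}, the coefficients of $z^J$ in $p_{I,n}$ and $p_{I,n+1}$ differ by $\lesssim e^{-(\mu+\lambda-w(J))n}$. If $w(J)<\mu+\lambda$ they converge at this rate. Otherwise the monomial contributes $\lesssim e^{-(\mu+\lambda)n}$ on $Z_n$ and can be dropped. So one polynomial $p_I$ serves for all $n$. Since $e_q$ has order $\mu$, its monomials have $w(J)\geq\mu$.

By Borel's lemma there is a finite sum $P_1=\sum_{w(J)\geq\mu}a_J(y)z^J$ with $\partial^I_yP_1(0,z)=p_I(z)$ for all $I$. On the plaque of $q$, the difference $P_1(y,z)-P_1(y,z(q))$ has order $\mu+\lambda$, by Claim 1. So $P+P_1$ has the required property, and the claim is proved.

\medskip
A point of $\Lambda^s$ at distance $r$ from $x$ has $|y|\leq Cr$ and lies on the plaque of some $q\in Z_n$ with $n\geq c\log(1/r)$. Claim 2 with large $\mu$ and Taylor's formula in $y$ give $\Theta-P=O(r^N)$ at this point.
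\end{proof}

\begin{proof}[Proof of Theorem A]
In the real, complex, quaternionic and Cayley cases, $\lambda_1$ has multiplicity $m$, $m-1$, $m-3$ and $8$, which is at least two.

Conversely, suppose that $\dim V_\mu\geq2$ for some $\mu>0$. The measurable algebraic hull of a cocycle over a flow is amenable \cite[9.2.3]{Zi}, so it fixes a probability measure on projective space. By Furstenberg's lemma \cite[3.2.2]{Zi}, the flow therefore preserves a measurable conformal structure on $V_\mu^*$, or a measurable finite union of nonzero proper subspaces. Take the line spanned by the quadratic form, or the polynomials of some degree vanishing on the union. In both cases we get an invariant subbundle
$$0\neq K_0\subsetneq\Sym^k(V_\mu).$$

Put $\E=\Sym^kV$, so that $K_0\subset\E_{k\mu}$. Let $K^\pm$ be as in Lemma \ref{entropy}, and let $d=\dim K^+$ and $d_0=\dim K_0$. A $d$-plane meets $K^-$ in dimension at least $d_0$ exactly when its Pl\"ucker line lies in
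$$H=\Lambda^{d_0}K^-\wedge\Lambda^{d-d_0}\E.$$
The bundle $H$ is $s$-smooth and contains the $u$-smooth line $F=\Lambda^dK^+$. So it contains $\bar F$, which is approximately smooth by Proposition \ref{envelope}.

If $M$ is not locally symmetric, Theorem B gives $\gamma F_x\subset H_x$ for all $\gamma\in\Sp(V_x)$. Every element of $\operatorname{GL}(V_\mu)$ extends to a symplectic map $\gamma$ preserving the Oseledets splitting. For such a map $\gamma K^+\cap K^-=\gamma K_0\cap K_0$, so $\gamma K_0=K_0$. This contradicts the irreducibility of $\Sym^k(V_\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Identify $V_x$ with the normal Jacobi fields along the geodesic $\gamma$ of $x$. The quadratic forms
$$q_t(J)=\langle R(J(t),\dot\gamma(t))\dot\gamma(t),J(t)\rangle+|J(t)|^2$$
are smooth sections of $\Sym^2V^*\cong\Sym^2V$. Their span is invariant, and it is approximately smooth because rational $t$ suffice. By hypothesis the forms have a common nontrivial zero, so the span is proper. Now $\Sym^2V$ is irreducible under the symplectic group. By Theorem B, either $M$ is locally symmetric or all the $q_t$ vanish. In the second case the curvature is constant.
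\end{proof}

\begin{corollary}[\cite{OAI}]\label{katok}
If the Liouville measure has maximal entropy, then $M$ is locally symmetric.
\end{corollary}

\begin{proof}
We may assume that $M$ is orientable. Let $h$ be the entropy. By the hypothesis, the logarithmic unstable Jacobian is cohomologous to $h$. So there are H\"older sections $\xi^u$ of $\Lambda^mE^u$ and $\xi^s$ of $\Lambda^mE^s$, multiplied by $e^{ht}$ and $e^{-ht}$ under the flow, with $\omega^m(\xi^s\wedge\xi^u)=1$. By the usual product formula for the densities, $\xi^u$ is $u$-smooth and $\xi^s$ is $s$-smooth.

Let the flow act on $\Lambda^mV\oplus\R$ by $e^{-ht}Dg_t\oplus1$. The line spanned by $(\xi^u,1)$ lies in the $s$-smooth hyperplane $\{(\xi,c):c=\omega^m(\xi^s\wedge\xi)\}$. So its envelope projects isomorphically onto an approximately smooth invariant subbundle $K\subset\Lambda^mV$. The equation $c=0$ defines a subbundle $K'$ of corank one, and $K/K'$ has exponent $h>0$. If $K$ and $K'$ were invariant under the symplectic group, this exponent would be zero.
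\end{proof}

\section{Isotropic foliations with flat leaves}

Here we prove the global obstruction on which Theorem B depends. Its geometric content is the following lemma, in which leaves are taken in $S\tilde M$.

\begin{lemma}\label{compact}
Let $a\in W^u(x)$, $a\neq x$. The set of pairs $(b,\sigma)\in W^s(x)\times W^s(a)$ with $\sigma\in W^u(b)$ is bounded.
\end{lemma}

\begin{proof}
Write $v^\pm$ for the endpoints of a vector $v$, and $O^\pm(v)$ for the open horoballs centered at $v^\pm$ with the foot of $v$ on their boundary. For a pair as above, $O^-(\sigma)=O^-(b)$ is disjoint from $O^+(b)=O^+(x)$.

Suppose that $b_j\to\infty$. Then $\sigma_j^-=b_j^-\to x^+\neq a^+$. So $\sigma_j$ converges to a vector $\sigma\in W^s(a)$ with $\sigma^-=x^+$. The concentric horoballs $O^-(\sigma)$ and $O^+(x)$ meet, so $O^-(\sigma_j)$ meets $O^+(x)$ for large $j$. This is a contradiction. The case $\sigma_j\to\infty$ is symmetric.
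\end{proof}

\begin{proposition}\label{noflat}
Let $\F\subset V$ be an approximately smooth, invariant, involutive subbundle. Suppose that it has an approximately smooth invariant connection $D$ along $\F$ which is flat and torsion free. Then $\F\subset E^s$ or $\F\subset E^u$.
\end{proposition}

If $\F$ were smooth everywhere, its leaves would contain arbitrarily long closed $su$-quadrilaterals, against Lemma \ref{compact}. The work is to construct a large piece of a leaf.

\begin{proof}
We have $\F=\A\oplus\B$ with $\A\subset E^u$ and $\B\subset E^s$. Suppose that both ranks $k=\dim\A$ and $l=\dim\B$ are positive.

The connection is described by the bundle of $1$-jets of sections of $\F$ with vanishing $D$-derivative. So by Proposition \ref{leafwise} all jets of $(\F,D)$ are $s$-smooth and $u$-smooth. On good stable leaves $\B$ is smooth and integrable. It is totally geodesic, because its second fundamental form $\B\otimes\B\to\F/\B$ is an invariant map from negative to positive exponents. The same holds for $\A$ on good unstable leaves.

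Call a point \emph{typical} if it lies on good stable and unstable leaves and has the recurrence properties used below. By Fubini's theorem we can fix a typical $x$ such that typical points are dense in $W=W^s(x)$ and in the leaves $\A(x)$ and $\B(x)$. We pass to $S\tilde M$. Choose a typical point $a\neq x$ joined to $x$ by a geodesic of $(\A,D)$.

Geodesics of $(\B,D)$ starting at $a$ reach arbitrarily far in $W^s(a)$: pull back segments of a fixed size from return times of the forward orbit. By Lemma \ref{compact}, there is such a geodesic $\sigma:[0,1]\to W^s(a)$ with
\begin{equation}\label{far}
\sigma(1)\notin\bigcup_{b\in W}W^u(b).
\end{equation}
By the same lemma, the points $b\in W$ with $W^u(b)\cap W^s(a)\neq\emptyset$ form a relatively compact subset of some open ball $Y\subset W$.

Near a ball of $W$ somewhat larger than $Y$, we choose coordinates whose coordinate fields $X_1,\dots,X_{2m+1}$ have two properties. Formally along $W$, the fields $X_1,\dots,X_{k+l}$ are a parallel frame of $\F$. On $W$, the fields $X_{k+1},\dots,X_{k+l}$ span $\B$. Near a typical point such coordinates are given by the exponential map of $D$ from a transversal. By recurrence they can be pulled back to any ball. Let $\rho$ denote the coordinates of index greater than $k+l$; they are formal first integrals of $\F$.

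Consider the map
$$e(y,u)=\exp(u_1X_1+\dots+u_kX_k)\,y,\qquad y\in W,\ u\in\R^k,$$
as a formal power series in $u$. Use normal coordinates $(y,\nu)$ around $W_n=f^{-n}W$. After a unique formal change of the variable $y$, of the form $f^{-n}y+O(u)$, the map $f^{-n}\circ e$ becomes a graph
$$\Phi_n(y,u)=(y,\Psi_n(y,u)),\qquad\Psi_n=\sum_{j\geq1}\psi_{n,j}(y)u^j.$$
Let $\tau_n=\sum_{j\geq0}\tau_{n,j}(y)u^j$ be the value along $\Phi_n$ of the image under $f^{-n}$ of one of the following: a field $X_i$, a form of the dual coframe, or $\rho$.

\claim{Claim 1: On the image under $f^{-n}$ of a fixed neighborhood of $\overline Y$,
$$\psi_{n,j}=O(e^{-j\lambda n}),\qquad\tau_{n,j}=O(A^ne^{-j\lambda n}),$$
and the same bounds hold for each derivative in $y$. The number $A$ depends neither on $j$ nor on the order of the derivative. For $\rho$ one can take $A=1$.}

Write $f^{-1}(y,\nu)=(P(y,\nu),Q(y,\nu))$. Then
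\begin{equation}\label{recursion}
\begin{aligned}
\Psi_{n+1}(P(y,\Psi_n),u)&=Q(y,\Psi_n),\\
\tau_{n+1}(P(y,\Psi_n),u)&=L(y,\Psi_n)\tau_n,
\end{aligned}
\end{equation}
where $P,Q,L$ have uniformly bounded derivatives. So $\psi_{n+1,j}$ equals $T\psi_{n,j}$ plus products of derivatives of lower coefficients, of total degree $j$. The same is true of $\tau_{n+1,j}$, with exactly one factor $\tau$ in each product. By Lemma \ref{contraction} and induction on $j$, it suffices to bound the coefficients themselves on a $\delta$-dense set, for every $\delta$.

The coefficient $\psi_{n,1}$ is a transported section of $V/E^s$, so it is $O(e^{-\lambda n})$ everywhere, and then so are its derivatives. In the same way the $1$-jets of the transported frame and coframe are $O(A^n)$, and the transported $\rho$ is $O(1)$, with all their derivatives along $W_n$.

For the other coefficients we use the points given by \eqref{net}, where the jets of $(\F,D)$ of any prescribed order are uniformly bounded. Let $s_n(y)u\in\F_y$ be the component orthogonal to $\B_y$ of $\sum u_if^{-n}_*X_i$. It is determined by $\psi_{n,1}$, and $E^s,E^u$ are uniformly transverse. So at these points $s_n$ has jets of size $O(e^{-\lambda n})$.

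The parallel fields commute, and the last $l$ of them are tangent to $W_n$. Hence
$$(y,u)\mapsto\exp^D_y(s_n(y)u)$$
differs from $\Phi_n$ only by a formal change of $y$. In the variables $y$ and $u'=e^{-\lambda n}u$ this map has bounded jets, and it is the inclusion for $u'=0$. So $\Psi_n$ has bounded jets in $(y,u')$, which is the required estimate.

At the same points, $(\F,D)$ has formal flat coordinates with bounded jets. In them, the transported frame and coframe are affine along the leaves and $\rho$ is constant along the leaves, because they come from other flat coordinates. Their values at $\exp^D_y(s_n(y)u)$ are thus given linearly by their $1$-jets at $y$. So $A^{-n}\tau_n$ has bounded jets in $(y,u')$. This proves the claim.

\claim{Claim 2: For every $R>0$ there are a manifold $\mathcal D$, a $C^2$ map $\phi:\mathcal D\to S\tilde M$, a homeomorphism $(\pi,u):\mathcal D\to Y\times\{|u|<R\}$ with $u$ smooth, and commuting $C^1$ vector fields $\hat X_1,\dots,\hat X_{k+l}$ on $\mathcal D$, such that:
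\begin{enumerate}
\item $\phi(\zeta)\in W^u(\pi(\zeta))$;
\item the vectors $\tilde X_i=d\phi(\hat X_i)$ are everywhere independent, and on $u=0$ we have $\phi=\pi$ and $\tilde X_i=X_i$;
\item $du_j(\hat X_i)=\delta_{ij}$, and $\rho\circ\pi$ is constant along each $\hat X_i$;
\item where $\pi(\zeta)$ is typical, the $\tilde X_i$ span $\F$ and have zero $D$-derivative along every $\hat X_j$.
\end{enumerate}}

In (4) we use the version of $(\F,D)$ that is smooth on $W^u(\pi(\zeta))$.

Truncate $\Psi_n$ and $\tau_n$ at a large degree $N$, keeping the notation. Below, $A_1$ denotes various constants independent of $N$. By Claim 1 and Taylor's formula in $u'$, the equations \eqref{recursion} now hold on $|u|\leq R$ with errors $O(A_1^ne^{-N\lambda n})$ in $C^2$. For $n\geq n_0$, the map $y\mapsto P(y,\Psi_n(y,u))$ is within $O(e^{-\lambda n})$ of $f^{-1}$ in $C^3$, and it is expanding.

Starting from $y_{n_0}=y$, define
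$$y_{n+1}=P(y_n,\Psi_n(y_n,u)),\qquad\pi(y,u)=\lim_n f^ny_n.$$
Then $d(y_n,f^{-n}\pi(y,u))=O(e^{-\lambda n})$. By expansion, for each $b\in Y$ and each $u$ exactly one such sequence stays close to $f^{-n}b$, and it depends continuously on $(b,u)$. This defines the open set $\mathcal D$ of pairs $(y,u)$ and the homeomorphism.

Consider $f^n\Phi_n(y_n,u)$ and $f^n_*\tau_n(y_n,u)$ as functions on $\mathcal D$. The $C^3$ norms of $f^n$ and of $(y,u)\mapsto y_n$ are $O(A_1^n)$. So consecutive terms differ by $O(A_1^ne^{-N\lambda n})$ in $C^2$. For large $N$ they converge to a map $\phi$, fields $\tilde X_i$ and covectors along $\phi$, and a function $\tilde\rho$. By Claim 1, $\tilde\rho=\rho\circ\pi$. The same summation shows that $f^{-n}\phi$ is within $O(e^{-N\lambda n})$ of $\Phi_n(y_n,u)$, which gives (1). For large $n_0$ it also shows that $f^{-n_0}\phi(\cdot,u)$ is $C^1$-close to the inclusion. So $\phi(\cdot,u)$ is an immersion.

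Before truncation, the following identities hold formally along $\Phi_n$, for $i,j\leq k+l$:
\begin{itemize}
\item the frame and coframe are dual;
\item $f^{-n}_*X_i$ lies in $\F$ and is the image under $d\Phi_n$ of a vector field on which $du_j$ takes the value $\delta_{ij}$;
\item along that vector field, $\rho\circ f^n$ has zero derivative and $f^{-n}_*X_j$ has zero $D$-derivative.
\end{itemize}
Let $b=\pi(\zeta)$ be typical. Choose times $n\to\infty$ at which the jets of $(\F,D)$, to a high fixed order, are bounded on $W^u_{loc}(f^{-n}b)$. The point $(y_n,u')$ is within $O(e^{-\lambda n})$ of $(f^{-n}b,0)$. So by Claim 1 and Taylor's formula the truncated objects satisfy these identities at $(y_n,u)$ up to $O(A_1^ne^{-(N-2)\lambda n})$, with the jet of $(\F,D)$ taken at $f^{-n}\phi(\zeta)$. Applying $f^n$ costs another factor $A_1^n$. Hence the limits satisfy the identities exactly at $\zeta$.

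Such points $\zeta$ are dense. So the $\tilde X_i$ are independent everywhere, and they are everywhere images of vectors $\hat X_i$ with $du_j(\hat X_i)=\delta_{ij}$. Since $\phi(\cdot,u)$ is an immersion, the $\hat X_i$ are unique and of class $C^1$. We have obtained (2), (3) and (4). As $D$ is torsion free, $d\phi[\hat X_i,\hat X_j]=0$ on a dense set, and these brackets annihilate $u$. So they vanish. This proves the claim.

\medskip
Let $\mathcal L$ be the orbit of the fields $\hat X_i$ through the point where $(\pi,u)=(x,0)$. By (2), $\phi$ immerses $\mathcal L$. By (3), $\pi(\mathcal L)\subset\B(x)$. By (4) and continuity, $d\phi(T\mathcal L)$ is everywhere the sum of a $k$-plane in $E^u$ and an $l$-plane in $E^s$, and both planes vary continuously.

Near any $\zeta\in\mathcal L$, the points of $\mathcal L$ mapped into $W^s_{loc}(\phi(\zeta))$ form a $C^1$ submanifold $\mathcal L^s$ of dimension $l$. Indeed, they lie in the $l$-manifold cut out by $k$ suitable functions vanishing on that leaf. They fill it, since by Peano's theorem coordinate segments in $\R^l$ lift to curves in $\mathcal L$ tangent to the stable $l$-planes. We define $\mathcal L^u$ in the same way.

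\claim{Claim 3: If $\phi(\zeta)\in W^u(x)$, then $\phi(\mathcal L^u)$ is open in a leaf of $\A$ and the $\tilde X_i$ are parallel along it. If $\phi(\zeta)\in W^s(a)$, the same holds for $\phi(\mathcal L^s)$ and $\B$.}

In the first case $\pi=x$ on $\mathcal L^u$, and we apply (4). In the second case $\pi$ is injective on $\mathcal L^s$, so by invariance of domain it is an open map to $\B(x)$. Thus (4) holds on a dense subset of $\mathcal L^s$. By Lemma \ref{good}, it holds there also for the version of $(\F,D)$ that is smooth on $W^s(a)$. By continuity it holds on all of $\mathcal L^s$.

\medskip
By Claim 3, the broken geodesic from $x$ to $a$ to $\sigma(1)$ lifts locally to $\mathcal L$. Each of its two pieces lifts as an orbit of a constant combination of the $\hat X_i$. The coefficients are those of the velocity in the frame obtained by parallel transport from $x$, so they do not depend on $R$. By (3), for large $R$ we have $|u|<R-1$ along the lift. By (1) and the choice of $Y$, the point $\pi$ stays in a compact subset of $Y$. So the whole path lifts, and $\sigma(1)\in\phi(\mathcal D)$. By (1), this contradicts \eqref{far}.
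\end{proof}

\section{Proof of Theorem B}

We first attach a Lie algebra to the flow. A \emph{$k$-frame} at $x$ is the $k$-jet of a Darboux chart of the local orbit space centered at $x$. An approximately smooth field $\psi$ of $k$-frames gives a cocycle $c(t,x)=\psi_{g_tx}^{-1}g_t\psi_x$ in the algebraic group of $k$-jets of symplectic maps fixing $0\in\R^{2m}$.

By the descending chain condition, we can choose $\psi$ and a real algebraic group $G_k$ containing the values of $c$, so that no change of $\psi$ by an approximately smooth $G_k$-valued map moves $c$ into a proper algebraic subgroup. We do this successively, with $G_{k+1}$ inside the preimage of $G_k$. The kernels of the projections are unipotent, so by minimality $G_{k+1}$ maps onto $G_k$, and the frames can be made compatible. We get formal charts $\psi_x$ and a group $G=\varprojlim G_k$ with finitely many components. Let $\h$ be its Lie algebra.

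\begin{lemma}\label{constant}
Consider a bundle associated with $G_k$ whose fiber is a real algebraic variety. In the frames $\psi$, every approximately smooth invariant section is a.e.\ equal to a single point, fixed by $G_k$. If $G_k$ is reductive, the frames $\psi G_k$ agree a.e.\ with a smooth principal subbundle.
\end{lemma}

\begin{proof}
Orbits are locally closed, so by ergodicity the section takes values in a single orbit $G_k/H$. Local sections of $G_k\to G_k/H$, patched measurably, give a change of frames that moves $c$ into $H$. So $H=G_k$.

A reductive algebraic subgroup is the stabilizer of a vector with closed orbit in some representation \cite[Theorem 3.8]{BH}. This vector defines an invariant section, which is smooth by Proposition \ref{hartogs} and lies everywhere in the closed orbit.
\end{proof}

So we must prove that $G_1=\Sp(2m,\R)$ unless $M$ is locally symmetric.

\begin{lemma}\label{algebra}
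There is a closed transitive Lie algebra $\LL$ of formal symplectic vector fields, with isotropy $\h$, having the following properties.
\begin{enumerate}
\item $\LL$ is normalized by a group $\hat G=G\cup j_0G$, where $j_0$ reverses $\omega$.
\item A formal tensor, distribution or connection invariant under $\LL$ and $G$ is, in the chart $\psi_x$ for a.e.\ $x$, the infinite jet of an approximately smooth invariant object. If it is invariant under $\hat G$, that object is invariant under the flip.
\item For a.e.\ $x$, the Oseledets grading of the jets at $x$ is given by a diagonalizable element $\delta\in\h$. It has real nonzero eigenvalues on $\LL/\h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta=\psi^{-1}d\psi$. This is a $1$-form on $SM$ with values in formal symplectic vector fields. Since $c$ takes values in $G$, the form $\theta$ sends the flow direction into $\h$, and modulo $\h$ it is invariant. By Lemma \ref{constant}, applied at each order, $\LL=\theta_x(T_xSM)+\h$ is independent of $x$ and normalized by $G$. Then $d\theta$ also takes values in $\LL$, and the Maurer--Cartan equation shows that $\LL$ is a Lie algebra.

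Put $j(x)=\psi_{\iota x}^{-1}\iota\psi_x$, so that $j(g_tx)=c(-t,\iota x)j(x)c(t,x)^{-1}$. At each order, ergodicity places $j$ in a single double coset $G_kj_0G_k$, where we may take $j_0=j(x_0)$ for a typical $x_0$. As in Lemma \ref{constant}, this reduces $c$ to $G_k\cap j_0^{-1}G_kj_0$. So $j_0$ normalizes $G$ and $j(x)\in j_0G$. The identity $j(\iota x)j(x)=1$ gives $j_0^2\in G$. Differentiating the definition of $j$ shows that $j_0$ normalizes $\LL$.

For (2), transport the formal object by $\psi_x$. The failure of this family of jets to be the family of jets of its own values is measured by the Lie derivative along $\theta$, which vanishes.

For (3), recall that $G_k$ is the stabilizer of a line in a tensor space. The corresponding invariant line bundle lies in one Oseledets space. So the grading operator preserves it and belongs to the Lie algebra of $G_k$.
\end{proof}

We use the following results of Guillemin and Cartan.

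\begin{theorem}[\cite{Gu1,Gu2}]\label{cartan}
A closed transitive complex Lie algebra of formal vector fields without nonzero abelian ideals has a minimal closed ideal. Such an ideal is isomorphic to $R\,\hat\otimes\,\C[[t_1,\dots,t_p]]$ with $R$ simple. If $R$ is infinite-dimensional, it is the algebra of all, of the divergence-free, of the symplectic, or of the contact formal vector fields. The subalgebra $R_0$ of fields vanishing at the origin is then its unique maximal open subalgebra.
\end{theorem}

In the infinite-dimensional case let $R\supset R_0\supset R_1\supset\cdots$ be the standard filtration, weighted in the contact case. It is invariant under all automorphisms, and $[R_i,R_j]\subset R_{i+j}$. We need two more facts, which can be read off the four series:
\begin{itemize}
\item[(C1)] $R_j\subset[R,R_{j+1}]+R_{j+1}$ for $j\geq0$;
\item[(C2)] $R_0/R_1$ is $\mathfrak{gl}$, $\mathfrak{sl}$, $\mathfrak{sp}$ or $\mathfrak{csp}$, and none of its roots is the negative of a weight of $R/R_0$.
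\end{itemize}

\begin{proof}[Proof of Theorem B]
We will use that $E^s$, restricted to a fiber of $SM$, is isomorphic to $TS^m$.

\claim{Claim 1: There is no smooth invariant $\omega$-orthogonal splitting of $V$ into two or more nonzero subbundles, permuted by the flip, for which the summands of $\omega$ are closed.}

Such a splitting splits $E^s$, and hence $TS^m$. The Euler class then shows that $m$ is odd, so $m\geq3$. Group the summands as $V=V'\oplus V''$, of ranks $2m'$ and $2m''$, so that the flip preserves or exchanges $V'$ and $V''$. Since $m'\neq m''$, it preserves them. So it changes the sign of both summands $\omega',\omega''$.

For $m\geq3$ the group $H^2(SM,\R)$ comes from $M$, and the flip acts trivially on it. Hence $\omega'=d\beta'$ and $\omega''=d\beta''$, where we may take $\beta'+\beta''=\alpha$. By Stokes' theorem,
$$\int\beta'\wedge\omega'^{\,m'}\wedge\omega''^{\,m''}=\int\beta''\wedge\omega'^{\,m'+1}\wedge\omega''^{\,m''-1}=0.$$
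The integral with $\beta''$ in place of $\beta'$ vanishes in the same way. But $\alpha\wedge\omega'^{\,m'}\wedge\omega''^{\,m''}$ is a volume form. This proves the claim.

\medskip
Next, note the following consequence of Proposition \ref{noflat}:
\begin{equation}\label{none}
\parbox{0.85\textwidth}{there is no nonzero isotropic formal foliation, with a flat torsion-free connection on its leaves, invariant under $\LL$ and $\hat G$.}
\end{equation}
Indeed, by Lemma \ref{algebra} it would give a subbundle $\F\subset V$, involutive in $SM$ because it is isotropic. Being invariant under the flip, $\F$ lies in neither $E^s$ nor $E^u$.

\claim{Claim 2: Every nonzero closed $\hat G$-invariant ideal $\mathfrak i$ of $\LL$ is transitive.}

Let $\mathcal K$ be the distribution spanned by $\mathfrak i$. It is nonzero, invariant and involutive. Its orthogonal $\mathcal K^\perp$ is involutive, being the common kernel of the closed forms $\omega(Y,\cdot)$, $Y\in\mathfrak i$. Since $\mathfrak i$ preserves $\mathcal K^\perp$, the coisotropic distribution $\mathcal K+\mathcal K^\perp$ is involutive too. The Hamiltonian fields of its first integrals commute and span $\mathcal K\cap\mathcal K^\perp$. Declaring them parallel defines a flat connection. By \eqref{none}, $\mathcal K\cap\mathcal K^\perp=0$.

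So the formal space is a symplectic product. The projection onto $\mathcal K$ defines an invariant tensor, which is smooth by Proposition \ref{hartogs}. Claim 1 now gives $\mathcal K^\perp=0$.

\claim{Claim 3: One of the following holds.
\begin{enumerate}
\item[(a)] $\LL=\R^{2m}\rtimes\h$, and $\h$ acts linearly and semisimply.
\item[(b)] $\LL$ is finite-dimensional and semisimple, and $\h$ is the centralizer of a semisimple element.
\item[(c)] Over $\C$, the formal space is a symplectic product with tangent spaces $V_1,\dots,V_s$, and $G_1$ has Lie algebra $\bigoplus\mathfrak{sp}(V_i)$.
\end{enumerate}}

We complexify, and adjoin complex conjugation to $\hat G$. Invariant objects then descend to $\R$. A closed ideal has only finitely many images under $\hat G$.

Suppose that $\LL$ has a nonzero abelian ideal. The sum of the images of its closure is nilpotent, and the center of this sum is an invariant abelian ideal. By Claim 2 it is transitive. So it consists of the translations in suitable coordinates, and $\h$ is linear. Every $\hat G$-invariant subspace of translations is an ideal. So $\hat G$ acts irreducibly, and we are in case (a).

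Otherwise let $I_1,\dots,I_s$ be the images of a minimal closed ideal. They commute, and $\LL=\sum I_i+\h$ by Claim 2. The unique maximal closed ideal $R\,\hat\otimes\,(t_1,\dots,t_p)$ of $I_1$ is preserved by the identity component of $G$. It is therefore an ideal of $\LL$, and so $I_1=R$ is simple.

View $\omega$ at the origin as a $2$-cocycle on $\LL$ with kernel $\h$. By the cocycle identity, $I_i$ is $\omega$-orthogonal to its centralizer. Hence the orbits of the $I_i$ decompose the formal space as a symplectic product. The centralizer of $\sum I_i$ is an ideal contained in $\h$, so it is zero. Note also that the centralizer of $\delta$ in $\LL$ lies in $\h$.

If $R$ is finite-dimensional, its derivations are inner, so $\LL=\bigoplus I_i$. Then $\omega(Y,Y')=B(\xi,[Y,Y'])$ for some $\xi$, where $B$ is the Killing form, and $\h$ is the centralizer of $\xi$. It contains the centralizer of $\delta$, hence a Cartan subalgebra. So $\xi$ is semisimple, and we are in case (b).

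Let $R$ be infinite-dimensional, and put $\h'=\h\cap R\subset R_0$. If $\h'=R_0$, then $R$ preserves a symplectic form in its standard realization. So it consists of all symplectic fields, and we are in case (c). Suppose instead that $\h'\neq R_0$, and let $j\geq0$ be maximal with $R_j\not\subset\h'$. The cocycle identity gives $\omega([R,R_{j+1}],R_0)=0$, so by (C1)
$$\omega(R_j,R_0)=0.$$

If $j=0$, then $\omega$ embeds $R_0/\h'$ in the dual of $R/R_0$, as $\h'$-modules. The centralizer of $\delta$ in $R_0$ lies in $\h'$, and its image in $R_0/R_1$ contains a Cartan subalgebra. A lift of a generic element of that subalgebra acts on $R_0/\h'$ with roots as eigenvalues. This contradicts (C2).

If $j\geq1$, let $\mathfrak a$ be the sum of the subalgebras $R_j$ of all the $I_i$. Then $\mathfrak a+\h$ is a $\hat G$-invariant subalgebra, and it defines a nonzero isotropic invariant foliation. The sum of the $R_{j+1}$ is an ideal of $\mathfrak a+\h$ contained in $\h$, so it acts trivially on the leaf through the origin. It contains $[\mathfrak a,\mathfrak a]$. Thus $\mathfrak a$ acts on this leaf as a transitive abelian algebra, and defines a flat connection on it, invariant under $\mathfrak a+\h$ and $\hat G$. By transitivity the connection extends $\LL$-invariantly to all leaves. This contradicts \eqref{none}, and the claim is proved.

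\claim{Claim 4: Case (a) does not occur, and in case (b) the manifold $M$ is locally symmetric.}

In both cases all the groups $G_k$ are isomorphic and reductive. By Lemma \ref{constant} they define smooth principal bundles. The associated bundle with fiber $\LL$ has the smooth flat connection $d+\ad\theta$, whose parallel sections are local vector fields on the orbit space. The space of oriented geodesics of $\tilde M$ has the homotopy type of $S^m$, so it is simply connected. Hence $\LL$ is realized on it by global vector fields.

The flip acts on these fields by an automorphism $\iota_*$ that commutes with the deck transformations. So $\iota_*$ is a parallel invariant section of the bundle of endomorphisms over $SM$. By Lemma \ref{constant} it is constant in the frames $\psi$ and commutes with $G$. Being parallel, it commutes with $\ad\LL$. The center of $\LL$ is trivial, since it is an ideal that centralizes $\delta$. So $\iota_*$ is the identity: the flip preserves every field of $\LL$, while it reverses $\omega$.

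In case (a) the function $\omega(Y,Y')$ is a nonzero constant for two suitable translations. This is a contradiction.

In case (b), define the moment map $\mu$ by $\omega_v(Y,Y')=B(\mu(v),[Y,Y'])$. It takes values in the orbit of a semisimple element $\xi$ under the connected adjoint group $S$, and $\mu(-v)=-\mu(v)$. Let $\eta$ be the hyperbolic part of $\xi$ if this is nonzero, and let $\eta=\xi$ otherwise. Restricting to a fiber of $S\tilde M$, we get an odd continuous map $S^m\to S\eta$.

Take a Cartan decomposition $\LL=\mathfrak k\oplus\mathfrak p$ with $\eta$ in $\mathfrak p$ or in $\mathfrak k$, and let $\mathsf K$ be the maximal compact subgroup. By Mostow's decomposition \cite{Mo}, the formula $ke^Y\eta\mapsto k\eta$, for $Y\in\mathfrak p$ orthogonal to the centralizer of $\eta$, defines a retraction $S\eta\to\mathsf K\eta$. The element $-\eta$ is conjugate to $\eta$ under $S$, hence under $\mathsf K$, and it has the same centralizer. So the retraction is odd, and we obtain an odd map $S^m\to\mathsf K\eta$.

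If $\eta$ is hyperbolic, then $\dim\mathsf K\eta=\frac12\dim S\eta\leq m$. If $\eta=\xi$ is elliptic, then $B$ induces an invariant nondegenerate quadratic form on $V$, for which $E^s$ and $E^u$ are null. Its signature is therefore $(m,m)$, and $\dim\mathsf K\eta=m$.

The induced map $\R P^m\to\mathsf K\eta/\pm$ pulls back the class of the double cover to the generator of $H^1(\R P^m,\mathbb Z/2)$, whose $m$-th power is nonzero. Hence $\dim\mathsf K\eta=m$ and the map has odd degree. So $\mathsf K\eta$ is a mod $2$ homology sphere.

If $\eta$ is elliptic, $\mathsf K\eta$ is a complex flag manifold, so $m=2$. Then $\ad\mu$ defines an invariant continuous conformal structure on $E^u$, and Theorem \ref{BFL} applies.

If $\eta$ is hyperbolic, the equality of dimensions shows that its centralizer is $\h$. In particular $\eta$ has a nonzero component in each simple factor. The sum of the mod $2$ Betti numbers of $\mathsf K\eta$ is the cardinality of the orbit of $\eta$ under the restricted Weyl group \cite{BS}. This orbit therefore has two points, and $\LL$ has real rank one. So $\delta$ is a multiple of $\eta$. Thus $E^u$ and $E^s$ are the sums of the eigenspaces of one sign of the hyperbolic part of $\ad\mu$, at almost every point and, by continuity, everywhere. They are smooth, and Theorem \ref{BFL} applies.

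\claim{Claim 5: In case (c), either $G_1=\Sp(2m,\R)$ or $M$ has constant curvature.}

The group $G_1$ is reductive, so it defines a smooth structure. Finite covers of $SM$ come from finite covers of $M$. On one of them, the $V_i$ are smooth invariant subbundles of $V\otimes\C$, permuted by the flip and by conjugation. The corresponding summands of $\omega$ are closed. By Claim 1, either $s=1$, which is the desired conclusion, or $s=2$ and $V_2=\overline{V_1}$.

In the second case $V$ has a smooth invariant complex structure $J$ such that $\omega_J=\omega(J\cdot,\cdot)$ is a closed $2$-form. The tangent space to a fiber $S^m$ is the graph of a map $U:E^s\to E^u$. The symmetric form $\langle v,w\rangle=\omega(v,Uw)$ is definite: up to sign, it is the sum of the second fundamental forms of the two horospheres. We have
$$\omega_J(v+Uv,\,Jv+UJv)=\langle Jv,Jv\rangle+\langle v,v\rangle\neq0\qquad(v\neq0).$$
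So $\omega_J$ is a symplectic form on $S^m$, and $m=2$. Then $J$ is an invariant conformal structure on $E^u$, and Theorem \ref{BFL} applies.

\medskip
By Claims 3, 4 and 5, if $M$ is not locally symmetric then $G_1=\Sp(2m,\R)$. Theorem B now follows from Lemma \ref{constant}.
\end{proof}

\begin{thebibliography}{CNS2}

\bibitem[AV]{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem[BFL]{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[BH]{BH} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

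\bibitem[BS]{BS} R. Bott and H. Samelson, \emph{Applications of the theory of Morse to symmetric spaces}, Amer. J. Math. 80 (1958).

\bibitem[Bu1]{Bu1} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. 109 (2018).

\bibitem[Bu2]{Bu2} C. Butler, \emph{Characterizing symmetric spaces by their Lyapunov spectra}, arXiv:1709.08066.

\bibitem[CNS1]{CNS1} C. Connell, T. Nguyen and R. Spatzier, \emph{Hyperbolic rank rigidity for manifolds of $1/4$-pinched negative curvature}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[CNS2]{CNS2} C. Connell, T. Nguyen and R. Spatzier, \emph{Carnot metrics, dynamics and local rigidity}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[FL]{FL} P. Foulon and F. Labourie, \emph{Sur les vari\'et\'es compactes asymptotiquement harmoniques}, Invent. Math. 109 (1992).

\bibitem[Gr]{Gr} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988.

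\bibitem[Gu1]{Gu1} V. Guillemin, \emph{A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras}, J. Differential Geom. 2 (1968).

\bibitem[Gu2]{Gu2} V. Guillemin, \emph{Infinite dimensional primitive Lie algebras}, J. Differential Geom. 4 (1970).

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{A geometric characterization of negatively curved locally symmetric spaces}, J. Differential Geom. 34 (1991).

\bibitem[Hu]{Hu} T. Humbert, \emph{Katok's entropy conjecture near real and complex hyperbolic metrics}, arXiv:2409.11197.

\bibitem[Jo]{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KS]{KS} B. Kalinin and V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).

\bibitem[Le]{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lyapunov exponents, Lecture Notes in Math. 1186, Springer, 1986.

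\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).

\bibitem[LT]{LT} F.-C. Liu and W.-S. Tai, \emph{Approximate Taylor polynomials and differentiation of functions}, Topol. Methods Nonlinear Anal. 3 (1994).

\bibitem[Ma]{Ma} B. Malgrange, \emph{Le groupo\"ide de Galois d'un feuilletage}, Monogr. Enseign. Math. 38 (2001).

\bibitem[MT]{MT} F. Micena and A. Tahzibi, \emph{A note on rigidity of Anosov diffeomorphisms of the three torus}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem[Mi]{Mi} D. Mitsutani, \emph{Simplicity of the Lyapunov spectrum for classes of Anosov flows}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Some new decomposition theorems for semi-simple groups}, Mem. Amer. Math. Soc. 14 (1955).

\bibitem[OAI]{OAI} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint, September 2026, \texttt{github.com/openai/math}.

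\bibitem[SY]{SY} R. Saghin and J. Yang, \emph{Lyapunov exponents and rigidity of Anosov automorphisms and skew products}, Adv. Math. 355 (2019).

\bibitem[TY]{TY} A. Tahzibi and J. Yang, \emph{Invariance principle and rigidity of high entropy measures}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[Yu]{Yu} C. Yue, \emph{Quasiconformality in the geodesic flow of negatively curved manifolds}, Geom. Funct. Anal. 6 (1996).

\bibitem[Zi]{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
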